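\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathcal{S}^{d-1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Sp}{\mathrm{Sp}}

\title{Optimal Hashing Trade-offs for Pairwise Summations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study data structures that approximate $\frac1{|X|}\sum_{x\in X}e^{\phi(\ip{x,y})}$ for $n$ unit vectors $X$ and a query $y$. For convex $\phi$ with Lipschitz constant $\ell\ln n$, $\ell<1$, Charikar and Siminelakis obtained query time $n^{\ell+o(1)}$ with space $n^{1+\ell+o(1)}$. We give, for every constant $\ell$ and every quasi-convex $\phi$, a complete trade-off between query time and space per point, and show that no scheme in the list-of-points model of hashing can beat it. In near-linear space no assumption on the shape of $\phi$ is needed, and the query time is always sublinear: it is $n^{1-1/\ell^2+o(1)}$ for $\ell\ge\sqrt3$. In the original range $\ell\le 1$, quasi-convex functions admit near-linear space with query time $n^{0.081\ell^2+o(1)}$.

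The same bounds hold for the Gaussian kernel on all of $\R^d$. For densities at least $\tau$ and space $\tau^{-1-o(1)}$, we lower the query exponent from the $0.173$ of Charikar, Kapralov, Nouri and Siminelakis to $0.081$. Here our lower bound is $2/27\approx0.074$, and this gap remains open.
\end{abstract}

\section{Introduction}

Partition functions, kernel density estimates and softmax normalizers are all averages of a pairwise function over a large data set. They must be recomputed for every new query, so one would like to avoid reading the whole set. Given $X\subset\R^d$ and a positive function $w$, the problem is to preprocess $X$ so that
\[
Z(y)=\frac1{|X|}\sum_{x\in X}w(x,y)
\]
can be approximated within a factor $1\pm\epsilon$ for any query $y$.

Charikar and Siminelakis \cite{CS19} considered $w(x,y)=e^{\phi(\ip{x,y})}$ on the unit sphere, with $\phi$ convex and with Lipschitz constant $L(\phi)$. Uniform sampling needs up to $e^{2L(\phi)}$ samples. Their main theorem reduces this to about $e^{L(\phi)}$, which is sublinear in $n=|X|$ when $L(\phi)<(1-\delta)\ln n$. They also showed that, under SETH, no fixed polynomial saving is possible for all $L(\phi)=O(\log n)$ without expensive preprocessing. This leaves the question: \emph{for each Lipschitz constant and each amount of space, how fast can a query be?}

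\begin{table}[t]
\centering\small
\caption{Selected bounds, without factors $d$, $\epsilon^{-2}$ and arbitrarily small powers. A star marks a bound that is optimal in the sense of Theorem~\ref{thm:lower}.}\label{tab}
\medskip
\begin{tabular}{llll}
\toprule
Setting & Space & Query time & Source\\
\midrule
sphere, $L=\ell\ln n$, $\ell<1$ & $n^{1+\ell}$ & $n^{\ell}$ & \cite{CS19}\\
\quad $\ell\le1$ & $n$ & $n^{0.081\ell^2}$ & Theorem \ref{thm:total}\\
\quad $\ell\ge\sqrt3$ & $n$ & $n^{1-1/\ell^2}$ & Theorem \ref{thm:main} $\star$\\
\midrule
Gaussian, $Z(y)\ge\tau$ & $n\tau^{-0.173}$ & $\tau^{-0.173}$ & \cite{CKNS}\\
 & $n\tau^{-(3-2\sqrt2)}$ & $\tau^{-(3-2\sqrt2)}$ & Theorem \ref{thm:gauss} $\star$\\
 & $\tau^{-1}$ & $\tau^{-0.173}$ & \cite{CKNS}\\
 & $\tau^{-1}$ & $\tau^{-0.081}$ & Theorem \ref{thm:gauss}\\
 & $\tau^{-4.15}$ & $\tau^{-0.05}$ & \cite{Asym}\\
 & $\tau^{-4.15}$ & $\tau^{-0.02}$ & Theorem \ref{thm:gauss}\\
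\bottomrule
\end{tabular}
\end{table}

\subsection{Our results}

A function $\phi$ is \emph{quasi-convex} if $\phi(\rho)\le\max\{\phi(\rho_1),\phi(\rho_2)\}$ whenever $\rho_1\le\rho\le\rho_2$. Convex functions and monotone functions are quasi-convex. For $\ell>0$ and $s\ge0$ define
\begin{equation}\label{eq:q}
q(\ell,s)=\Big(\max_{0\le\alpha\le\min\{1,1/\ell\}}\Big\{\sqrt{\ell\alpha(1-\alpha^2)}-\alpha\sqrt s\Big\}\Big)^2 .
\end{equation}
We always have $0<q(\ell,s)<1$.

\begin{theorem}[Main Result]\label{thm:main}
Fix $\ell,\eta>0$ and $s\ge0$. For large $n$, every $\epsilon\in(0,1)$ and every $X\subset\Sph$ with $|X|\le n$, there is a data structure of size $O(d\epsilon^{-2}|X|\,n^{s+\eta})$ with the following property. Given $y\in\Sph$ and a quasi-convex $\phi$ with $L(\phi)\le\ell\ln n$, it returns a $(1\pm\epsilon)$-approximation to $Z(y)$ with probability $0.9$, in time $O(d\epsilon^{-2}n^{q(\ell,s)+\eta})$. For $s=0$ this holds for every $\phi$ with $L(\phi)\le \ell\ln n$, quasi-convex or not.
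\end{theorem}

The function $\phi$ may be chosen at query time. Two special cases are near-linear space and the balanced point $s=q(\ell,s)$, where the query exponents are, respectively,
\[
\begin{cases}\frac{2}{3\sqrt3}\,\ell,&\ell\le\sqrt3,\\[2pt] 1-\ell^{-2},&\ell\ge\sqrt3,\end{cases}
\qquad\text{and}\qquad
\begin{cases}(3-2\sqrt2)\,\ell,&\ell\le1+\sqrt2,\\[2pt] \frac{\ell-1}{\ell+1},&\ell\ge1+\sqrt2.\end{cases}
\]
When $X$ is large compared with $e^{L(\phi)}$, most of it can be discarded and the space put to better use. For $\sigma\ge1$ let
\[
c(\sigma)=\min\Big\{\frac{0.081}{\sigma},\ \frac1{16(\sigma-1)}\Big\}.
\]

\begin{theorem}\label{thm:total}
Fix $\sigma\ge1$ and $\eta>0$. For large $L$, $\epsilon\ge e^{-O(L)}$ and every finite $X\subset\Sph$, quasi-convex functions with $L(\phi)\le L$ can be summed with the same accuracy in space $O(d\epsilon^{-2}e^{(\sigma+\eta)L})$ and query time $O(d\epsilon^{-2}e^{(c(\sigma)+\eta)L})$.
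\end{theorem}

For $L=\ell\ln n$ with $\ell\le1$, the choice $\sigma=1/\ell$ gives the second row of Table~\ref{tab}.

\paragraph{Extension to $\R^d$.} For the Gaussian kernel, a lower bound $\tau$ on the density takes the place of $e^{-L}$. The points need not be bounded.

\begin{theorem}\label{thm:gauss}
Let $w(x,y)=e^{-\|x-y\|^2}$ on $\R^d$. Fix $\ell,\eta>0$, $s\ge0$ and $\sigma\ge1$, let $\tau$ be small and $\epsilon\ge\tau^{O(1)}$. For queries with $Z(y)\ge\tau$, a $(1\pm\epsilon)$-approximation can be returned with probability $0.9$ using, up to a factor $O(d\epsilon^{-2}\tau^{-\eta})$,
\begin{enumerate}
\item[(a)] space $|X|n^{s}$ and time $n^{q(\ell,s)}$, if $|X|\le n$ and $\tau=n^{-\ell}$;
\item[(b)] space $|X|\tau^{-s}$ and time $\tau^{-q(1,s)}$, for every $X$;
\item[(c)] space $\tau^{-\sigma}$ and time $\tau^{-c(\sigma)}$, for every $X$.
\end{enumerate}
\end{theorem}

\paragraph{Lower bounds.} Our lower bounds are in the list-of-points model of \cite{ALRW}, in which the query scans the contents of buckets that were fixed in advance (Section~\ref{sec:lower}).

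\begin{theorem}\label{thm:lower}
Consider $2$-approximating $Z(y)$ with probability $0.9$, either for $\phi(\rho)=L\rho$ or for the Gaussian kernel with $\tau=e^{-L}$, in dimension $\Theta(L^2)$.
\begin{enumerate}
\item[(a)] Let $L=\ell\ln n$ and $q<q(\ell,s)$. No list-based data structure has space $|X|n^{s+o(1)}$ and query time $n^{q+o(1)}$ for all $X$ with $|X|\le n$.
\item[(b)] Let $\sigma\ge1$ and $c<1/(16\sigma)$, or $\sigma=1$ and $c<2/27$. No list-based data structure has space $e^{(\sigma+o(1))L}$ and query time $e^{(c+o(1))L}$ for all $X$.
\end{enumerate}
A data structure of any kind with these bounds would beat the trade-off of \cite{ALRW} for near neighbor search on random instances.
\end{theorem}

Thus the exponents in Theorems~\ref{thm:main} and~\ref{thm:gauss}(a,b) match the lower bound for all values of the parameters. The exponent $c(\sigma)$ matches it asymptotically as $\sigma\to\infty$, but we do not determine the optimum for a fixed $\sigma$.

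\subsection{Motivation: a single planted point}
Suppose that $X$ consists of $n'$ random points and that $y$ has inner product $\alpha$ with one of them. For $\phi(\rho)=L\rho$ this point outweighs all the others as long as $n'\ll e^{L\alpha}$. Estimating $Z(y)$ then amounts to detecting a near neighbor. Inserting $n'=e^{L\alpha}$ into the known trade-off for that problem, and taking the worst $\alpha$, gives \eqref{eq:q}. Theorem~\ref{thm:main} says that arbitrary data sets, which may have many points at every angle from $y$, are no harder.

\subsection{Our techniques}

\paragraph{Dominant points.} Give each point an exponential clock that runs at speed $w(x,y)$. The first ringing time determines $Z(y)$. If points are grouped by their clock values, which do not depend on $y$, then the winner carries almost a constant share of the weight of its group. It therefore suffices to find dominant points.

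\paragraph{Centering at the mean.} A point at inner product $\gamma$ can be dominant only if at most about $e^{Lr}$ points have inner product above $\gamma-r$. Suppose the mean of the data is at the origin. Then a constant fraction of the points have inner product at least about $0$, so there are only about $e^{L\gamma}$ points in all. These two facts are enough for one tree of asymmetric Gaussian filters to reach the exponent \eqref{eq:q}.

\paragraph{Averaging over scales.} In $\R^d$ most of the data may be far away from the query, and the center must be updated as the search descends. The distance scale of a bucket then follows a path that we do not control. We bound the work in two ways, one for paths that stay at large scales and one for paths that do not. In a suitable parametrization both bounds are convex, so Jensen's inequality reduces every path to a constant one (Lemma~\ref{lem:jensen}).

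\subsection{Previous work}

\paragraph{Hashing-based summation.} Hashing-based estimators \cite{CS17} give query time $\tau^{-1/2}$ for the Gaussian kernel, and \cite{CS19} extends them to log-convex functions. The closest work to ours is that of Charikar, Kapralov, Nouri and Siminelakis \cite{CKNS}. They introduced the reduction, by subsampling, to near neighbor search under density constraints. They obtained the exponent $0.25$ with data-independent hashing, and $0.173$ with recursive data-dependent hashing analyzed by a linear program. Asymmetric filters were applied to this reduction in \cite{Asym}, giving the exponent $0.1865$ in space $\tau^{-1}$ and $0.05$ in space $\tau^{-4.15}$.

\paragraph{Near neighbor search.} Our filters are those of \cite{BDGL,ALRW,Chr}. Recentering subsets of the data is the idea behind data-dependent hashing \cite{AINR,AR}, and the bucket mean has been used for a related purpose in \cite{ARS}. Exponential clocks go back at least to \cite{Cohen}. In the form of the Gumbel trick they were combined with inner product search in \cite{ME,MLE}.

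\paragraph{Comparison.} The density constraints, the filters and recursive recentering all come from these works. What is new is that centering at the mean suffices, together with the two-bound convexity analysis. These replace dense cluster removal and the linear program, and they give the whole trade-off in closed form.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} sets up the tools and states the general theorem. Section~\ref{sec:sphere} proves it on the sphere and Section~\ref{sec:euclid} proves it in $\R^d$. Section~\ref{sec:lower} contains the lower bounds, Section~\ref{sec:proofs} the deferred proofs, and Section~\ref{sec:open} open questions.

\section{Preliminaries}\label{sec:prelim}

We work on a real RAM that can sample Gaussian and exponential variables and can evaluate $\phi$ in constant time. Let $N\to\infty$ and $\epsilon\ge N^{-O(1)}$. We assume $|X|\le N^\kappa$ for a fixed $\kappa\in(0,\infty]$, and consider three settings.
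\begin{itemize}
\item[(Q)] The points lie on $\Sph$, $\phi$ is quasi-convex, and $L(\phi)\le\ln N$.
\item[(L)] The points lie on $\Sph$, and $L(\phi)\le\ln N$.
\item[(G)] The points lie in $\R^d$, $w(x,y)=N^{-\|x-y\|^2}$, and $Z(y)\ge1/N$.
\end{itemize}
Throughout, $\delta\le1/12$ is a small constant with $1/\delta$ an integer. Constants in $O(\cdot)$ that appear \emph{in exponents} do not depend on $\delta$; other constants may. We write $A\lesssim B$ for $A\le N^{o(1)}B$, and omit factors of $d$ in proofs.

\subsection{Schedules}
For $c,s\ge0$ and $a,b,\alpha\in[0,1)$ let
\[
F_{c,s}(\alpha)=\frac{(\sqrt c+\alpha\sqrt s)^2}{1-\alpha^2},\qquad a\ominus b=\frac{a-b}{1-ab}.
\]
The function $F_{c,s}$ is nondecreasing.

\begin{definition}
A \emph{schedule} is a number $c>0$ together with a bounded function $s:[0,1)\to[0,\infty)$. It is \emph{feasible} if
\begin{equation}\label{eq:feas}
F_{c,s(a)}(a\ominus b)\ge\min\{\kappa,\ a-b\}\qquad\text{for all }0\le b\le a<1 .
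\end{equation}
Its space on $k$ points is $\Sp(k)=\sup_a\min\{k,N^a\}\,N^{s(a)}$.
\end{definition}

\begin{theorem}\label{thm:general}
Fix a feasible schedule and $\eta>0$. In settings (Q) and (G), and in setting (L) if $s\equiv0$, there is a data structure of size $O(d\epsilon^{-2}N^\eta\,\Sp(|X|))$ that returns a $(1\pm\epsilon)$-approximation to $Z(y)$ with probability $0.9$ in time $O(d\epsilon^{-2}N^{c+\eta})$. It does not depend on $\phi$, and is built in time $\mathrm{poly}(d)\,\epsilon^{-2}N^\eta(\Sp(|X|)+|X|)$.
\end{theorem}

\begin{lemma}\label{lem:sched}
The following schedules are feasible:
\begin{enumerate}
\item[(a)] $c=q(\ell,s_0)/\ell$ and $s\equiv s_0/\ell$, for $\kappa=1/\ell$;
\item[(b)] $c=q(1,s_0)$ and $s\equiv s_0$, for $\kappa=\infty$;
\item[(c)] $c=c(\sigma)$ and $s(a)=\sigma-a$, for $\kappa=\infty$.
\end{enumerate}
\end{lemma}

Theorem~\ref{thm:main} follows from (a) with $N=n^\ell$; if $\epsilon<1/n$ we simply scan $X$. Theorem~\ref{thm:total} follows from (c) with $N=e^L$, since then $\Sp\le N^\sigma$. Theorem~\ref{thm:gauss} follows from the three parts with $N=1/\tau$, after rescaling the points.

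\subsection{Basis of the approach}

\begin{definition}
A point $x^*\in P$ is a \emph{target} for $y$ if
\begin{equation}\label{eq:target}
\sum_{x\in P}w(x,y)\le N^\delta w(x^*,y),
\end{equation}
and, in setting (G), also $|P|\le N^{1+\delta}w(x^*,y)$. A \emph{finder} for $P$ is a randomized data structure that maps a query to a list of points of $P$. For each fixed query and target, the list must contain the target with probability at least $1/2$.
\end{definition}

\begin{proposition}\label{prop:race}
Suppose that every $P\subseteq X$ with $|P|\le N^3$ has a finder of size $S\ge1$ and query time $T\ge1$. Then $Z(y)$ can be $(1\pm\epsilon)$-approximated with probability $0.9$ in space $O(\epsilon^{-2}S\log^2N)$ and time $O(\epsilon^{-2}T\log^2N)$.
\end{proposition}

To prove Theorem~\ref{thm:general} it is thus enough to build finders of size $\Sp(|P|)N^{O(\delta)}$ and query time $N^{c+O(\delta)}$, and then to let $\delta$ be small. Each finder will consist of $O(\log N)$ trees, one of which is right for the target. We bound the expected size of every tree and the expected search time in the right tree. A construction or a search is aborted when it exceeds ten times that bound. By Markov's inequality this costs at most $0.2$ in success probability. Each tree is built in time $N^{O(\delta)}$ times its size, in addition to the time for peeling (Lemma~\ref{lem:peel}).

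\subsection{Analytical tools}

We use the following averaging fact repeatedly.
\begin{quote}
(A) If a function on a finite set has mean $\beta$ and takes values in an interval of length $\Gamma$, then it is at least $\beta-\delta$ on a fraction at least $\delta/(\Gamma+\delta)$ of the set. The same holds for ``at most $\beta+\delta$''.
\end{quote}
The \emph{variance} of a finite set with mean $m$ is the average of $\|x-m\|^2$ over the set.

\begin{lemma}[Peeling]\label{lem:peel}
Let $P$ lie in a ball of constant radius. One can partition $P$ into $O(\log 2|P|)$ parts $P_i$ and find sets $R_i$ with $P_i\subseteq R_i\subseteq P$, means $m_i$ and variances $V_i$, such that $\|x-m_i\|^2\le V_i+\delta$ for all $x\in P_i$. If $P\subset\Sph$, one can also require each $R_i$ to have variance at most $\delta^2$ in every direction. The running time is $\mathrm{poly}(d)\,|P|\log 2|P|$.
\end{lemma}
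\begin{proof}
Let $R_i$ be the set of points not yet assigned, and let $P_i$ consist of those that satisfy the inequality. By Markov's inequality $|P_i|\ge\frac{\delta}{V_i+\delta}|R_i|$, so a constant fraction is removed in each round. The strengthening, which is needed only in setting (L), is proved in Section~\ref{sec:proofs}.
\end{proof}

\subsection{Gaussian filters}

Fix $a\in[0,1)$ and $c,s\ge0$, and write $F=F_{c,s}$. Let $M=N^{1/K}$ for a constant $K$, and put
\[
t=\sqrt{2\ln M},\qquad \theta_u=\frac{\sqrt c+a\sqrt s}{\sqrt{1-a^2}},\qquad\theta_v=\frac{\sqrt s+a\sqrt c}{\sqrt{1-a^2}}.
\]
Let $g$ be a standard Gaussian vector. A unit data vector $u$ \emph{passes} $g$ if $\ip{g,u}\ge t\theta_u$, and a unit query vector $v$ passes $g$ if $\ip{g,v}\ge t\theta_v$. A \emph{bank} for $a$ is a list of independent vectors $g$, of the length given by the next lemma.

\begin{lemma}\label{lem:bank}
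There is a length $M^{\theta_v^2+c+o(1)}=M^{O(1/(1-a))}$ for which, for all unit vectors $u,v$:
\begin{enumerate}
\item[(i)] in expectation $u$ passes at most $M^{s+o(1)}$ vectors of the bank and $v$ passes at most $M^{c+o(1)}$;
\item[(ii)] if $\ip{u,v}\ge a$, then some vector is passed by both with probability at least $1-1/M$;
\item[(iii)] if $\ip{u,v}\le b$ with $0\le b\le a$, then in expectation at most $M^{c-F(a\ominus b)+o(1)}$ vectors are passed by both.
\end{enumerate}
\end{lemma}

A \emph{filter tree} for $a$ has depth $K$, and its root holds a given set of unit vectors. Each internal node draws its own bank. For every $g$ in the bank it has a child that holds those of its points that pass $g$; empty children are omitted. The query enters the children whose vectors it passes, and reports the points in the leaves it reaches.

Apply Lemma~\ref{lem:bank} at each of the $K$ levels. In expectation, each point is stored $\lesssim N^s$ times and the query enters $\lesssim N^c$ nodes. A point with $\ip{u,v}\ge a$ is reported with probability $1-o(1)$. A point with $\ip{u,v}\le b$, where $0\le b\le a$, is reported $\lesssim N^{c-F(a\ominus b)}$ times in expectation.

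\section{Finding Dominant Points on the Sphere}\label{sec:sphere}

\subsection{Quasi-convex functions}\label{sec:qc}

\paragraph{Preprocessing.} Peel $P$ by Lemma~\ref{lem:peel}. Parts with at most $N^{8\delta}$ points are stored as they are. For $x\in P_i$ we have $\|x-m_i\|\le1+\delta/2$, because $V_i\le1$. Let $u(x)$ be the vector $(x-m_i)/(1+3\delta)$ with one coordinate appended to make it a unit vector. For every multiple $a$ of $\delta$ in $[\delta,1-2\delta]$ such that $|P_i|\le N^{a+8\delta}$, build a filter tree on $u(P_i)$ with parameters $a,c,s(a)$ and $K=\delta^{-2}$. Banks have length $N^{O(\delta)}$, so the total size is $\Sp(|P|)N^{O(\delta)}$.

\paragraph{Querying.} Report the small parts. Search every tree with $v=(y,0)$ and with $v=(-y,0)$.

\begin{proposition}\label{prop:qc}
In setting (Q) this is a finder with query time $N^{c+O(\delta)}$.
\end{proposition}
\begin{proof}
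Let $x^*\in P_i$ be a target and let $\gamma=\ip{x^*,y}$. By quasi-convexity, $\phi\ge\phi(\gamma)$ on all of $[\gamma,1]$ or on all of $[-1,\gamma]$. Since both signs of $y$ are tried, we may assume the former. Then a point with $\ip{x,y}\ge\gamma-r$, $r\ge0$, has weight at least $N^{-r}w(x^*,y)$, and \eqref{eq:target} gives
\begin{equation}\label{eq:dens}
\#\{x\in P:\ip{x,y}\ge\gamma-r\}\le N^{r+\delta}\qquad(r\ge0).
\end{equation}
Put $\beta=\ip{m_i,y}$. For $x\in P_i$ let
\[
b(x)=\ip{u(x),v}=\frac{\ip{x,y}-\beta}{1+3\delta},\qquad\text{so that}\quad|b(x)|\le\frac{1+\delta/2}{1+3\delta}\le1-2\delta .
\]
Let $a=\max\{0,\delta\lfloor b(x^*)/\delta\rfloor\}$. Then $\gamma-\beta\le a+4\delta$. The mean of $\ip{x,y}$ over $R_i$ is $\beta$, so (A) and \eqref{eq:dens} give
\begin{equation}\label{eq:size}
|P_i|\le|R_i|\le\tfrac3\delta\,\#\{x\in P:\ip{x,y}\ge\beta-\delta\}\le N^{a+8\delta}.
\end{equation}
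If $a=0$, the part is small and is reported. Otherwise the tree for $a$ was built, and it reports $x^*$ with probability $1-o(1)$.

It remains to bound the search in this tree. The nodes cost $N^{c+O(\delta)}$ in expectation. By \eqref{eq:dens} only $N^{O(\delta)}$ points have $b(x)>a$, and each is reported at most once per leaf reached. Divide the other points into the class $C_0=\{b(x)\le0\}$ and the classes $C_b=\{b-\delta<b(x)\le b\}$ for $b=\delta,2\delta,\dots,a$. By \eqref{eq:size} for $b=0$, by \eqref{eq:dens} for $b>0$, and since $|P|\le N^\kappa$,
\[
|C_b|\le N^{\min\{\kappa,a-b\}+O(\delta)} .
\]
The points of $C_b$ are reported $\lesssim|C_b|N^{c-F(a\ominus b)}$ times in expectation. This is at most $N^{c+O(\delta)}$ by \eqref{eq:feas}.
\end{proof}

\subsection{Arbitrary Lipschitz functions in near-linear space}

Without quasi-convexity, many points may lie above the target as well as below it. When $s=0$ these can be removed by a second threshold on the query side. In this case $\theta_v=a\theta_u$, $\theta_u^2=\theta_v^2+c$ and $F(\alpha)=c/(1-\alpha^2)$.

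\begin{lemma}\label{lem:window}
Let $s=0$ and $a\le 1-2\delta$. Let the query pass $g$ only if $t\theta_v\le\ip{g,v}\le t(a+\delta)\theta_u+2$. For a suitable bank length $M^{\theta_u^2+o(1)}$, parts (i) and (iii) of Lemma~\ref{lem:bank} still hold, and (ii) holds when $a\le\ip{u,v}\le a+\delta$. Moreover, if $\ip{u,v}\ge a+\delta+z$ with $z\ge0$, then in expectation at most $M^{c-F(z)+o(1)}$ vectors are passed by both.
\end{lemma}

\begin{proposition}\label{prop:lip}
Let $s\equiv0$. With the stronger form of Lemma~\ref{lem:peel} and the banks of Lemma~\ref{lem:window}, the structure of Section~\ref{sec:qc} is a finder in setting (L), with query time $N^{c+O(\delta)}$.
\end{proposition}
\begin{proof}
Keep the notation of the previous proof, but now choose the sign of $y$ so that $\gamma\ge\beta$. In place of \eqref{eq:dens} we have
\begin{equation}\label{eq:dens2}
\#\{x\in P:|\ip{x,y}-\gamma|\le r\}\le N^{r+\delta}.
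\end{equation}
By Chebyshev's inequality, three quarters of $R_i$ satisfy $|\ip{x,y}-\beta|\le2\delta$. Hence $|P_i|\le\frac43N^{a+7\delta}\le N^{a+8\delta}$, as in \eqref{eq:size}. The target has $a\le b(x^*)\le a+\delta$, so it is reported as before. The bounds for the classes $C_b$ are unchanged, and $N^{O(\delta)}$ points have $a<b(x)\le a+\delta$.

For each multiple $z\ge0$ of $\delta$, \eqref{eq:dens2} shows that at most $N^{\min\{\kappa,z\}+O(\delta)}$ points have $b(x)-a-\delta\in(z,z+\delta]$. Each of them is reported $\lesssim N^{c-F(z)}$ times in expectation. Finally $F(z)\ge\min\{\kappa,z\}$, by \eqref{eq:feas} with $(a,b)=(z,0)$.
\end{proof}

\section{From the Unit Sphere to Euclidean Space}\label{sec:euclid}

We now build a finder in setting (G). Fix a query $y$ and a target $x^*$, and let $r_0=\|x^*-y\|^2$. Then $|P|\le N^{1-r_0+\delta}$. Sets with $|P|\le N^{4\delta}$ are reported in full, so we may assume $r_0<1-3\delta$.

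\subsection{Bounding the diameter}

We first apply random Fourier features \cite{RR}. Let $\Lambda=2/\delta$, draw $g_1,\dots,g_p$ independently from $\mathcal N(0,\frac2\Lambda I)$, and set
\[
\Phi(x)=\sqrt{\Lambda/2p}\,\big(\cos\ip{g_i,x},\ \sin\ip{g_i,x}\big)_{i\le p}.
\]
The quantity $r(x)=\|\Phi(x)-\Phi(y)\|^2$ is an average of $p$ independent variables in $[0,2\Lambda]$, and its mean is $\Lambda(1-e^{-\|x-y\|^2/\Lambda})$. By Hoeffding's inequality, for a suitable $p=O(\log N)$, with probability $0.9$ all $x\in P$ satisfy
\[
\min\{\|x-y\|^2,2\}-2\delta\le r(x)\le\|x-y\|^2+\delta .
\]
Assume this, and identify points with their images. All squared distances are now at most $4/\delta$.

Let $\xi$ be the multiple of $\delta$ in $[r_0+2\delta,r_0+3\delta)$. Then $2\delta\le\xi<1$, $r(x^*)\le\xi-\delta$, and
\begin{equation}\label{eq:gdens}
|P|\le N^{\min\{\kappa,1-\xi\}+4\delta},\qquad \#\{x\in P:r(x)\le E\}\le N^{\min\{\kappa,E-\xi\}+6\delta}\quad(E\ge\xi).
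\end{equation}
For $E<1$ the second bound follows from \eqref{eq:target}, because $r(x)\le E$ implies $\|x-y\|^2\le E+2\delta$. For $E\ge1$ it follows from the first bound.

We build one tree for each multiple $\xi\in[2\delta,1)$ of $\delta$ that satisfies the first bound in \eqref{eq:gdens}, with $s=s(1-\xi)$. The query searches all of them. From now on we fix $\xi$ and write $F=F_{c,s}$.

\subsection{Frames}

Let $\zeta=\delta^2$. A \emph{frame} is a tuple $(m,A,B,D)$, where $m$ is a point and $A,B,D$ are positive multiples of $\zeta$ with $A+B\le D$ and $\xi<D\le5/\delta$. We call $D$ its \emph{scale}. The frame \emph{fits} a data point $x$ if $A-\zeta\le\|x-m\|^2<A$, and it fits $y$ if $B-\zeta\le\|y-m\|^2<B$.

\begin{lemma}\label{lem:frame}
A frame defines maps $u,v$ to unit vectors such that, whenever it fits $x$ and $y$,
\[
1-\frac{r(x)+2\zeta}{D}\le\ip{u(x),v(y)}\le1-\frac{r(x)}D .
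\]
\end{lemma}
\begin{proof}
Let $h^2=(D-A-B)/2$ and
\[
x'=\big(x-m,\sqrt{A-\|x-m\|^2},\,0,\,h\big),\qquad y'=\big(y-m,\,0,\sqrt{B-\|y-m\|^2},\,h\big).
\]
Then $\|x'\|^2=A+h^2$, $\|x'\|^2+\|y'\|^2=D$, and $\|x'-y'\|^2\in[r(x),r(x)+2\zeta]$. Put $u=(x'/\|x'\|,0)$. The vector $2\sqrt{A+h^2}\,y'/D$ has norm at most $1$; append a coordinate to make it a unit vector $v$. Then $\ip{u,v}=2\ip{x',y'}/D=1-\|x'-y'\|^2/D$.
\end{proof}

A frame of scale $D$ is always used with a bank for $a=1-\xi/D$. The target then has $\ip{u,v}\ge a$. For $\xi\le E\le D$, a point with $r(x)\ge E$ has $\ip{u,v}\le1-E/D$, so Lemma~\ref{lem:bank}(iii) applies to it with the exponent
\[
G(D,E)=F\big((1-\xi/D)\ominus(1-E/D)\big).
\]
The next lemma is the main step of the analysis.

\begin{lemma}[Averaging over scales]\label{lem:jensen}
Let $\Gamma=(\sqrt c+\sqrt s)^2$.
\begin{enumerate}
\item[(a)] $G(D,E)$ is nondecreasing in $E$, $G(D,D)\le\Gamma D/\xi$, and $G(D,D)-G(D,D-h)\le\Gamma h/\xi$ for $0\le h\le D-\xi$.
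\item[(b)] For any $D_1\ge\dots\ge D_K\ge\xi$, at least one of the following holds:
\begin{align}
\tfrac1K\textstyle\sum_kG(D_k,D_k)&\ge\min\{\kappa,1-\xi\},\label{eq:far}\\
\tfrac1K\textstyle\sum_kG(D_k,E)&\ge\min\{\kappa,E-\xi\}\quad\text{for all }E\in[\xi,D_K].\label{eq:near}
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
In the variable $\omega=\frac{1-\alpha}{1+\alpha}$ we have $F(\alpha)=f(\omega)$, where
\[
f(\omega)=\frac{\Gamma}{4\omega}+\frac{(\sqrt c-\sqrt s)^2}{4}\,\omega+\frac{c-s}2 .
\]
This function is convex and nonincreasing on $(0,1]$. The map $\alpha\mapsto\omega$ turns $\ominus$ into division. Hence, with $z=1/(2D-\xi)$,
\begin{equation}\label{eq:G}
G(D,E)=f\Big(\frac{\xi(2D-E)}{E(2D-\xi)}\Big)=f\Big(\frac\xi E\big(1-(E-\xi)z\big)\Big),\qquad G(D,D)=f(\xi z).
\end{equation}

(a) Monotonicity is clear from the first expression, and $F(\alpha)\le\Gamma/(1-\alpha)$ gives the bound on $G(D,D)$. When $E$ falls from $D$ to $D-h$, the quantity $1/\omega=\frac{2D-\xi}{\xi}\cdot\frac E{2D-E}$ falls by at most $\frac{2D}\xi\cdot\frac{2h}D$. The derivative of $f$ with respect to $1/\omega$ is at most $\Gamma/4$.

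(b) Let $\bar z$ be the average of the numbers $z_k=1/(2D_k-\xi)$. Both arguments of $f$ in \eqref{eq:G} are affine in $z$, so Jensen's inequality applies. If $\bar z\le1/(2-\xi)$, then
\[
\tfrac1K\textstyle\sum_kG(D_k,D_k)\ge f(\xi\bar z)\ge G(1,1)=F(1-\xi),
\]
and \eqref{eq:feas} with $(a,b)=(1-\xi,0)$ gives \eqref{eq:far}. Otherwise $D_K<1$, and for $E\in[\xi,D_K]$,
\[
\tfrac1K\textstyle\sum_kG(D_k,E)\ge f\big(\tfrac\xi E(1-(E-\xi)\bar z)\big)\ge G(1,E)=F\big((1-\xi)\ominus(1-E)\big).
\]
Now \eqref{eq:feas} with $(a,b)=(1-\xi,1-E)$ gives \eqref{eq:near}.
\end{proof}

\subsection{The recentering tree}

The tree has depth $K=\delta^{-6}$, and $M=N^{1/K}$. Each node holds a set $S\subseteq P$, and the root holds $P$. Every other node also holds a frame that fits all of its points.

\paragraph{Preprocessing.} At an internal node, peel $S$ using Lemma~\ref{lem:peel} with $\zeta$ in place of $\delta$. Split each part into \emph{cells} according to the multiple $A$ of $\zeta$ for which $A-\zeta\le\|x-m\|^2<A$. There are $O(\log N)$ cells. Each comes with a set $R$, lying between the cell and $S$, whose mean is $m$ and whose variance $V$ satisfies $A\le V+2\zeta$.

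The frames \emph{available} to a cell are the node's own frame and all frames of the form $(m,A,B,D)$. There are constantly many. For each of them draw a fresh bank. For each vector in the bank create a child that holds this frame and the points of the cell that pass the vector, unless there are none.

\paragraph{Querying.} At a leaf, report all points. At an internal node, for each cell compute
\[
\Delta=V+\|y-m\|^2,
\]
which is the mean of $r(x)$ over $R$. If $\Delta\le\xi+2\zeta$, report the cell. Otherwise let $D'$ be the multiple of $\zeta$ in $[\Delta+3\zeta,\Delta+4\zeta)$, and let $B$ be the value that fits $y$. Note that $A+B\le D'$ and $\xi+5\zeta<D'\le5/\delta$. If the node is the root, or if $D'$ is smaller than the scale of the node's frame, select the frame $(m,A,B,D')$. Otherwise select the node's frame. Enter the children of the selected frame whose vectors are passed by $v(y)$.

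\begin{proposition}\label{prop:gauss}
These trees form a finder in setting (G), with size $\Sp(|P|)N^{O(\delta)}$ and query time $N^{c+O(\delta)}$.
\end{proposition}
\begin{proof}
Since $D/\xi=O(\delta^{-2})$, banks have length $M^{O(\delta^{-2})}\le N^{O(\delta)}$. By Lemma~\ref{lem:bank}(i), each point is stored $\lesssim N^s$ times and the query enters $\lesssim N^c$ nodes, in expectation. This gives the size bound, because the tree is built only if $|P|\le N^{1-\xi+4\delta}$.

Now consider the tree for the correct $\xi$. Every selected frame fits $y$. By Lemma~\ref{lem:bank}(ii), with probability $1-o(1)$ the query follows $x^*$ down the tree until it is reported. A cell that is reported early has $O(\#\{r(x)\le\xi+3\zeta\})\le N^{O(\delta)}$ points, by (A) and \eqref{eq:gdens}. It remains to bound the number of points in the leaves reached.

\paragraph{Step 1: types.} The scales selected along a path form a sequence $D_1\ge\dots\ge D_K>\xi+5\zeta$. There are constantly many such sequences, so fix one. A \emph{level-$k$ node} is a node at depth $k$ that the query enters through frames of scales $D_1,\dots,D_k$. For an interval $I$, let $n_k(I)$ be the expected number of pairs consisting of a level-$k$ node and a point $x$ in it with $r(x)\in I$. Write $n_k=n_k(\R)$. Let $T_k$ be the expected total size of the cells of level-$(k-1)$ nodes at which scale $D_k$ is selected. We must show that $n_K\le N^{c+O(\delta)}$.

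Banks are drawn independently of the cells and frames to which they are applied. So Lemma~\ref{lem:bank} gives
\begin{align}
n_k(I)&\lesssim M^{c}\min\{T_k,\,n_{k-1}(I)\}&&\text{for every }I,\label{eq:r1}\\
n_k(I)&\lesssim M^{c-G(D_k,E)}\min\{T_k,\,n_{k-1}(I)\}&&\text{if }I\subseteq[E,\infty),\ \xi\le E\le D_k.\label{eq:r2}
\end{align}
In particular $T_{k+1}\le n_k\lesssim M^cT_k$.

\paragraph{Step 2: what the mean certifies.} Suppose $D_{k+1}=D_k$. Then every cell counted in $T_{k+1}$ has $D'\ge D_k$, and so $\Delta>D_k-4\zeta$. By (A), a constant fraction of its set $R$ has $r(x)\ge D_k-5\zeta$. A node has only $O(\log N)$ cells. Using \eqref{eq:r2}, Lemma~\ref{lem:jensen}(a) and $\zeta/\xi\le\delta$, we get
\begin{equation}\label{eq:stay}
T_{k+1}\lesssim n_k\big([D_k-5\zeta,\infty)\big)\lesssim M^{c-G(D_k,D_k)+O(\delta)}\,T_k .
\end{equation}
Suppose instead that $j=1$ or $D_j<D_{j-1}$. Then every cell counted in $T_j$ has $\Delta\le D_j-3\zeta$. The other half of (A) gives
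\begin{equation}\label{eq:drop}
T_j\lesssim n_{j-1}([0,D_j]).
\end{equation}

\paragraph{Step 3: the first bound.} The scale drops at most $5\delta^{-3}$ times. At these steps, and at the last step, we use \eqref{eq:r1} in place of \eqref{eq:stay}. As $G=O(\delta^{-2})$, this loses a factor $M^{O(\delta^{-5})}=N^{O(\delta)}$ in total. Starting from $T_1\le|P|$ we obtain
\[
n_K\le|P|\cdot N^{\,c-\frac1K\sum_kG(D_k,D_k)+O(\delta)}.
\]
If \eqref{eq:far} holds, this is at most $N^{c+O(\delta)}$ by \eqref{eq:gdens}.

\paragraph{Step 4: the second bound.} Otherwise \eqref{eq:near} holds. Let $j$ be the first index with $D_j=D_K$, so that \eqref{eq:drop} applies. Cover $[0,D_K]$ by $[0,\xi)$ and by the intervals $[E,E+\zeta)$, where $E$ runs over the multiples of $\zeta$ in $[\xi,D_K]$. By \eqref{eq:gdens}, \eqref{eq:r1} and \eqref{eq:r2},
\[
T_j\le N^{O(\delta)}M^{c(j-1)}\Big(1+\sum_EN^{\min\{\kappa,E-\xi\}}M^{-\sum_{k<j}G(D_k,E)}\Big).
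\]
For $j\le k<K$ apply \eqref{eq:stay}, noting that $G(D_k,D_k)\ge G(D_k,E)\ge0$. For the last step apply \eqref{eq:r1}. This gives
\[
n_K\le N^{c+O(\delta)}\Big(1+\sum_EN^{\min\{\kappa,E-\xi\}-\frac1K\sum_kG(D_k,E)}\Big)\le N^{c+O(\delta)}.\qedhere
\]
\end{proof}

Propositions~\ref{prop:race}, \ref{prop:qc}, \ref{prop:lip} and \ref{prop:gauss} prove Theorem~\ref{thm:general}.

\section{Lower Bound for List-based Data Structures}\label{sec:lower}

In the \emph{planted problem} with parameters $n'$ and $\alpha\in(0,1)$, the data are $n'$ independent uniform points of $\{\pm1\}^d$, with $d=\omega(\log n')$. The query is obtained from a random data point $x^*$ by flipping each coordinate with probability $(1-\alpha)/2$. The goal is to find $x^*$.

A \emph{list-of-points} data structure fixes, possibly at random but independently of the data, sets $A_i$ and an index set $I(y)$ for each query. It stores the lists $X\cap A_i$, and on query $y$ it scans those with $i\in I(y)$. Space is the number of lists plus their total length. Query time is the same count over the scanned lists.

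\begin{theorem}[\cite{ALRW}, with approximation factor $1/(1-\alpha)$]\label{thm:alrw}
If a list-of-points data structure solves the planted problem with probability $2/3$ in space $(n')^{1+\rho_u}$ and query time $(n')^{\rho_q}$, then $\sqrt{\rho_q}+\alpha\sqrt{\rho_u}\ge\sqrt{1-\alpha^2}$.
\end{theorem}

We call a summation data structure \emph{list-based} if it stores and scans such lists, and its answer depends only on $y$, $|X|$, its randomness and the scanned lists. The model excludes data-dependent centers, which our upper bounds use, as does the upper bound of \cite{ALRW}. For this reason Theorem~\ref{thm:lower} also includes a reduction that is valid in any model.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $N=e^L$ and suppose that the data structure exists. We first choose $\alpha\in(0,1)$ and $s'\ge0$ so that, on at most $N^\alpha$ points, it has space $N^{\alpha+s'+o(1)}$ and query time $N^{c+o(1)}$ with
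\begin{equation}\label{eq:violate}
\sqrt c+\alpha\sqrt{s'}<\sqrt{\alpha(1-\alpha^2)}.
\end{equation}
In case (a), let $\alpha$ attain the maximum in \eqref{eq:q}, and put $c=q/\ell$ and $s'=s/\ell$. Note that $N^\alpha\le n$. In case (b), choose $\alpha\in(0,1/3]$ with $\sigma=(1+3\alpha^2)/(4\alpha)$, and put $s'=\sigma-\alpha=(1-\alpha^2)/(4\alpha)$. Then \eqref{eq:violate} reads $c<\alpha(1-\alpha^2)/4$. The right side equals $(1-\alpha^2)(1+3\alpha^2)/(16\sigma)\ge1/(16\sigma)$, and it equals $2/27$ when $\sigma=1$ and $\alpha=1/3$.

\paragraph{The planted point dominates.} Take a planted instance with $n'=\lceil N^{\alpha-2\delta}\rceil$ and $d=\Theta(L^2)$, scaled to the unit sphere. With probability $1-o(1)$ we have $\ip{x^*,y}=\alpha\pm o(1)$, and all other inner products with $y$ are $o(1)$ in absolute value. For the Gaussian kernel, scale the points further by $\sqrt{(1-\delta)L/2}$. The weight of a point at normalized inner product $\rho$ is then $N^{(1-\delta)(\rho-1)}$, so all weights exceed $\tau$. For either kernel, $x^*$ outweighs all other points together by a factor at least $N^{\delta-o(1)}$. A $2$-approximation of the sum over a subset therefore tells whether the subset contains $x^*$.

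For small $\delta$, \eqref{eq:violate} shows that $\rho_q=c/(\alpha-2\delta)$ and $\rho_u=(s'+2\delta)/(\alpha-2\delta)$ strictly violate the inequality of Theorem~\ref{thm:alrw}. In particular $\rho_q<1$.

\paragraph{Arbitrary data structures.} For each bit position, build $O(\log\log n')$ copies of the structure on the points whose index has that bit set. Majority votes reveal the index of $x^*$. This solves the planted problem with exponents $\rho_u+o(1)$ and $\rho_q+o(1)$.

\paragraph{List-based data structures.} Let $X'$ be $X$ with $x^*$ replaced by a fresh uniform point $x'$, and use the same randomness on both sets. With probability $0.8-o(1)$ the two answers differ, and then $x^*$ or $x'$ lies in a scanned list. The points of $X'$ are independent, identically distributed, and independent of $y$. By symmetry, $x'$ is scanned with probability at most $(n')^{\rho_q-1+o(1)}=o(1)$. So the same lists find $x^*$ with probability more than $2/3$, contradicting Theorem~\ref{thm:alrw}.
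\end{proof}

\section{Remaining Proofs}\label{sec:proofs}

\subsection{Schedules}
\begin{proof}[Proof of Lemma~\ref{lem:sched}]
In cases (a) and (b), the definition \eqref{eq:q} says that $F(\alpha)\ge\alpha$ for all $\alpha\in[0,1)$ with $\alpha\le\kappa$. Since $F$ is nondecreasing, $F(\alpha)\ge\min\{\kappa,\alpha\}$ for all $\alpha$. Now use $a\ominus b\ge a-b$.

In case (c), let $\alpha=a\ominus b$, so that $a-b=\alpha(1-a^2)/(1-a\alpha)$. We must show that
\[
J:=\sqrt{(a-b)(1-\alpha^2)}-\alpha\sqrt{\sigma-a}\le\sqrt{c(\sigma)} .
\]
Write $a=2z/(1+z^2)$ with $z\in[0,1)$. The inequality $(\alpha-z)^2\ge0$ is equivalent to $\frac{1-\alpha^2}{1-a\alpha}\le1+z^2$. Hence
\[
(a-b)(1-\alpha^2)\le\alpha(1-a^2)(1+z^2)=\alpha(1-a)(1+z)^2=\alpha\,\frac{(1-z^2)^2}{1+z^2}\le\alpha .
\]
For $\sigma>1$ this gives $J\le\sqrt\alpha-\alpha\sqrt{\sigma-1}\le1/(4\sqrt{\sigma-1})$. For every $\sigma\ge1$ we have $\sigma-a\ge\sigma(1-a)$, so
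\[
J\le\sqrt{1-a}\,\big((1+z)\sqrt\alpha-\alpha\sqrt\sigma\big)\le\frac{\sqrt{1-a}\,(1+z)^2}{4\sqrt\sigma}=\frac{(1-z)(1+z)^2}{4\sqrt{\sigma(1+z^2)}} .
\]
Finally, by the Cauchy--Schwarz inequality,
\[
(1-z)(1+z)^2=\frac{35+10z}{32}-\Big(z-\frac14\Big)^2\Big(z+\frac32\Big)\le\frac{\sqrt{1325}}{32}\sqrt{1+z^2},
\]
and $1325/(16\cdot32^2)<0.081$.
\end{proof}

\subsection{Exponential clocks}
\begin{proof}[Proof of Proposition~\ref{prop:race}]
Write $w_x=w(x,y)$ and $W=\sum_xw_x=|X|Z(y)$. Draw independent standard exponentials $U_x$. Then $Y=\min_xU_x/w_x$ is exponential with rate $W$. Let $\bar Y$ be the mean of $k=\lceil100/\epsilon^2\rceil$ independent copies of $Y$. By Chebyshev's inequality, $1/(|X|\bar Y)$ is a $(1\pm\epsilon)$-approximation to $Z(y)$ with probability $0.96$. Put $\lambda=\ln(100k)=O(\log N)$. It suffices to compute each copy exactly, with failure probability at most $4e^{-\lambda}$.

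Let $P_0=\{x:|X|U_x\le1\}$, and for $j\ge1$ let $P_j=\{x:2^{j-1}<|X|U_x\le2^j\}$. Keep only the classes with $2^j\le2\lambda N^2$ and $|P_j|\le6\lambda2^j$. There are $O(\log N)$ of them, each of size at most $N^3$. Store $P_0$, and build $O(\lambda)$ independent finders for every other class kept. The query minimizes $U_x/w_x$ over $P_0$ and all reported points.

We use the Chernoff bound in this form: a sum of independent $[0,1]$-valued variables with mean at most $\mu$ exceeds $6\mu$ with probability at most $2^{-6\mu}$. Since $\E|P_j|\le2^j$, all classes satisfy $|P_j|\le6\lambda2^j$ except with probability $e^{-\lambda}$. Also $YW\le\lambda$ except with probability $e^{-\lambda}$.

Let $x^*$ attain the minimum, write $w^*=w_{x^*}$, and suppose that $x^*\in P_j$ with $j\ge1$. Then
\begin{equation}\label{eq:class}
2^j<2|X|Yw^*=2\,YW\,w^*/Z(y)\le2\lambda w^*/Z(y).
\end{equation}
In every setting $w^*/Z(y)\le N^2$, so $P_j$ is kept. In setting (G) we also get $|P_j|\le12\lambda^2Nw^*\le N^{1+\delta}w^*$.

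To verify \eqref{eq:target}, condition on $x^*$ and on a value $Y\le\lambda/W$. These determine $j$. The other clocks are $U_x=Yw_x+U_x'$, with $U'_x$ independent standard exponentials. Each $x\ne x^*$ lies in $P_j$ with probability at most $2^j/|X|$. It can do so only if $Yw_x\le2^j/|X|<2Yw^*$. Thus $\sum_{x\in P_j\setminus\{x^*\}}w_x/(2w^*)$ is a sum of independent $[0,1]$-valued variables. By \eqref{eq:class} its mean is at most $2^jZ(y)/(2w^*)\le\lambda$. Except with probability $e^{-\lambda}$, therefore,
\[
\sum_{x\in P_j}w_x\le13\lambda w^*\le N^\delta w^* .
\]
So $x^*$ is a target in $P_j$, and some finder reports it except with probability $e^{-\lambda}$.
\end{proof}

\subsection{Filters}
\begin{proof}[Proof of Lemma~\ref{lem:bank}]
Let $\Psi$ be the standard Gaussian tail, so that $\Psi(t\theta)\le M^{-\theta^2}$ and $\Psi(t\theta)=M^{-\theta^2-o(1)}$ for fixed $\theta\ge0$. Direct computation gives
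\[
\theta_u-a\theta_v=\sqrt{c(1-a^2)},\qquad\theta_v-a\theta_u=\sqrt{s(1-a^2)},\qquad\theta_v^2+c=\theta_u^2+s .
\]
Let $p_0=\Psi(t\theta_v)\Psi(t\sqrt c)$, and take the length to be $\lceil\ln M/p_0\rceil$. Part (i) follows from the third identity.

If $\ip{u,v}=a$, then $\ip{g,u}=a\ip{g,v}+\sqrt{1-a^2}\,g'$ with $g'$ a standard Gaussian independent of $\ip{g,v}$. Both vectors pass when $\ip{g,v}\ge t\theta_v$ and $g'\ge t\sqrt c$, which has probability $p_0$. By Slepian's inequality the probability that both pass is nondecreasing in $\ip{u,v}$. This gives (ii).

For (iii), let $\lambda_1=\theta_u-b\theta_v$ and $\lambda_2=\theta_v-b\theta_u$, which are nonnegative because $b\le a$. Put $H=\lambda_1\theta_u+\lambda_2\theta_v$. If both vectors pass, then $\ip{g,\lambda_1u+\lambda_2v}\ge tH$. Moreover
\[
\|\lambda_1u+\lambda_2v\|^2\le\lambda_1^2+\lambda_2^2+2b\lambda_1\lambda_2=(1-b^2)H .
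\]
So both pass with probability at most $M^{-H/(1-b^2)}$, and
\[
\frac H{1-b^2}=\theta_v^2+\frac{(\theta_u-b\theta_v)^2}{1-b^2}=\theta_v^2+\frac{\big(\sqrt c\,(1-ab)+\sqrt s\,(a-b)\big)^2}{(1-ab)^2-(a-b)^2}=\theta_v^2+F(a\ominus b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Let $\rho=\ip{u,v}$, and write $\ip{g,v}=\rho\ip{g,u}+\sqrt{1-\rho^2}\,g'$ with $g'$ a standard Gaussian independent of $\ip{g,u}$. If $\rho\in[a,a+\delta]$, both vectors pass when $\ip{g,u}\in[t\theta_u,t\theta_u+1]$ and $g'\in[0,1]$. This has probability $p_1=M^{-\theta_u^2-o(1)}$, and we take the length to be $\lceil\ln M/p_1\rceil$. The length has the same exponent as before and the query's test is stricter, so (i) and (iii) persist.

If $\rho\ge a+\delta+z$, both vectors can pass only if $\ip{g,u}\ge t\theta_u$ and $\sqrt{1-\rho^2}\,g'\le2-tz\theta_u$. We have $\rho\ge z$ and $\theta_u^2\ge c$. So the expected number of vectors passed by both is at most $M^{-cz^2/(1-z^2)+o(1)}=M^{c-F(z)+o(1)}$.
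\end{proof}

\subsection{Peeling with small directional variance}
\begin{proof}[Proof of the second part of Lemma~\ref{lem:peel}]
In each round we first pass from the set of unassigned points to a subset $R$, of constant relative size, whose variance is at most $\delta^2$ in every direction. We then use $R$ as $R_i$.

Start with all unassigned points, and let $V\le1$ be the variance of the current set $R$. Compute a direction whose variance is within a factor $2$ of the largest, and stop if its variance is at most $\delta^2/2$. Otherwise cut $R$ along this direction into at most $5/\delta$ slabs of width $\delta/2$. Inside a slab the variance in this direction is at most $\delta^2/16$. By the law of total variance, the weighted average of the variances of the slabs is at most $V-\delta^2/4$.

The slabs that hold less than a $\delta^3/80$ fraction of $R$ together hold at most a $\delta^2/16$ fraction. So one of the other slabs has variance at most $(V-\delta^2/4)/(1-\delta^2/16)\le V-\delta^2/8$. Replace $R$ by that slab and repeat. This stops after at most $8/\delta^2$ steps.
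\end{proof}

\section{Open Questions}\label{sec:open}

\paragraph{Total space.} With space $\tau^{-1}$, our upper and lower bounds on the Gaussian query exponent are $0.081$ and $2/27$. The same gap appears on the sphere in near-linear space at $\ell=1$. The loss arises because the space per point $s(a)=\sigma-a$ is set by the size of the whole part, while the binding constraint in \eqref{eq:feas} can come from a smaller set of closer points, with $b>0$. We do not know whether $2/27$ can be attained.

\paragraph{General Lipschitz functions.} For $s>0$, points that are more correlated with the query than the target is can appear in many of its buckets. We use quasi-convexity to ensure that there are few of them. Does Theorem~\ref{thm:main} hold without this assumption for every $s$?

\paragraph{Accuracy.} Our bounds have the factor $\epsilon^{-2}$ of random sampling. For smooth kernels, discrepancy methods give $\epsilon^{-1}$ \cite{CKW}. Can this be combined with the exponent $q(\ell,s)$ when $\phi$ is linear?

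\begin{thebibliography}{99}\small
\bibitem{AINR} A. Andoni, P. Indyk, H. L. Nguyen and I. Razenshteyn. Beyond locality-sensitive hashing. SODA 2014.
\bibitem{ALRW} A. Andoni, T. Laarhoven, I. Razenshteyn and E. Waingarten. Optimal hashing-based time--space trade-offs for approximate near neighbors. SODA 2017. arXiv:1608.03580.
\bibitem{AR} A. Andoni and I. Razenshteyn. Optimal data-dependent hashing for approximate near neighbors. STOC 2015. arXiv:1501.01062.
\bibitem{ARS} A. Andoni, I. Razenshteyn and N. Shekel Nosatzki. LSH Forest: practical algorithms made theoretical. SODA 2017.
\bibitem{BDGL} A. Becker, L. Ducas, N. Gama and T. Laarhoven. New directions in nearest neighbor searching with applications to lattice sieving. SODA 2016.
\bibitem{CKNS} M. Charikar, M. Kapralov, N. Nouri and P. Siminelakis. Kernel density estimation through density constrained near neighbor search. FOCS 2020. arXiv:2011.06997.
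\bibitem{CKW} M. Charikar, M. Kapralov and E. Waingarten. A quasi-Monte Carlo data structure for smooth kernel evaluations. SODA 2024. arXiv:2401.02562.
\bibitem{CS17} M. Charikar and P. Siminelakis. Hashing-based-estimators for kernel density in high dimensions. FOCS 2017. arXiv:1808.10530.
\bibitem{CS19} M. Charikar and P. Siminelakis. Multi-resolution hashing for fast pairwise summations. FOCS 2019. arXiv:1807.07635.
\bibitem{Chr} T. Christiani. A framework for similarity search with space-time tradeoffs using locality-sensitive filtering. SODA 2017. arXiv:1605.02687.
\bibitem{Cohen} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. J. Comput. System Sci. 55 (1997).
\bibitem{Asym} Faster kernel density estimation via hashing based time--space tradeoffs. Submission to ICLR 2026. The title and exponents are quoted from memory; no proof here depends on this work.
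\bibitem{ME} S. Mussmann and S. Ermon. Learning and inference via maximum inner product search. ICML 2016.
\bibitem{MLE} S. Mussmann, D. Levy and S. Ermon. Fast amortized inference and learning in log-linear models with randomly perturbed nearest neighbor search. UAI 2017. arXiv:1707.03372.
\bibitem{RR} A. Rahimi and B. Recht. Random features for large-scale kernel machines. NIPS 2007.
\end{thebibliography}

\end{document}
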